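\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbf A}
\newcommand{\bb}{\mathbf b}
\newcommand{\nf}{\mathbf n}
\newcommand{\xx}{\mathbf x}
\newcommand{\rr}{\mathbf r}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\refine}{\mathtt{refine}}
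\newcommand{\enorm}[1]{|\hspace{-.3mm}|\hspace{-.3mm}|#1|\hspace{-.3mm}|\hspace{-.3mm}|}
\newcommand{\Cmark}{C_{\rm mark}}
\newcommand{\Copt}{C_{\rm opt}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step~#1.}}

\title[Instance optimal adaptive finite volume methods]{Instance optimality of adaptive\\ vertex-centered finite volume methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We analyze the lowest-order vertex-centered finite volume method for second-order linear elliptic problems in two and three dimensions. Refinement is steered by the weighted-residual error estimator and D\"orfler marking alone. We show that the algorithm converges linearly and that, for every bulk parameter $\theta<1$, its meshes are instance optimal for the total error. Optimal algebraic rates follow. No marking of data oscillations is needed, the problem may be indefinite, and the initial mesh may be arbitrarily coarse. The computed solutions are quasi-optimal in all but a bounded number of steps, and in all steps if the initial mesh is fine. The proofs also cover conforming linear finite elements, for which D\"orfler marking appears to have been known only to be rate optimal.
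\end{abstract}

\maketitle

\section{Introduction}

\subsection{Finite volume method}
The vertex-centered finite volume method (FVM), also called the box method, seeks a continuous piecewise affine function whose fluxes are balanced on each control volume of a dual mesh. This local conservation has a price: the test spaces of successive meshes are not nested, and Galerkin orthogonality is lost. Since~\cite{BR87,Hac89}, the method has usually been analyzed as a perturbation of the finite element method (FEM). The perturbation is in general small only on fine meshes. On a coarse mesh, the linear system can be singular even for pure diffusion; see Section~\ref{sec:singular}.

\subsection{A~posteriori error estimation and adaptive mesh-refinement}
We study the loop
\[
 \boxed{\tt SOLVE}\ \longrightarrow\ \boxed{\tt ESTIMATE}\ \longrightarrow\ \boxed{\tt MARK}\ \longrightarrow\ \boxed{\tt REFINE}
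\]
with the weighted-residual estimator $\eta_\ell$, the D\"orfler criterion~\cite{Dor96} with bulk parameter $\theta$, and newest vertex bisection (NVB). The quality of a mesh $\TT_\star$ is measured by its total error $E_\star$, the smallest sum of energy error and data oscillations that a discrete function can achieve. The loop is \emph{rate optimal} if its meshes $\TT_\ell$ realize every algebraic decay rate of the total error that some sequence of NVB meshes realizes. It is \emph{instance optimal} if, for all $\ell$ and all NVB meshes $\TT_\star$,
\begin{equation}\label{eq:instance}
 \Copt\,(\#\TT_\star-\#\TT_0)\le\#\TT_\ell-\#\TT_0
 \quad\Longrightarrow\quad E_\ell\le\Copt\,E_\star .
\end{equation}
The second property implies the first. It compares each single mesh with the best mesh of comparable size and refers to no approximation class.

For FEM, rate optimality for small $\theta$ goes back to~\cite{Ste07,CKNS08}; see~\cite{CFPP14} for an axiomatic treatment and~\cite{Fei22} for inf-sup stable problems. Indefinite problems on coarse initial meshes are treated in~\cite{BHP17}, under an assumption on the limit of the discrete spaces that can be enforced by additional marking. The axioms alone do not give optimal rates for large $\theta$~\cite{DK21}, but Diening and Storn~\cite{DS26} recently proved rate optimality for the Poisson problem for all $\theta<1$. Instance optimality without coarsening is known in two dimensions for a modified maximum marking, by work of Diening, Kreuzer, and Stevenson~\cite{DKS16}; see~\cite{KS16,IP21} for extensions and~\cite{Li26} for rates under plain maximum marking. We know of no such result for D\"orfler marking or in three dimensions.

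For FVM, residual estimators are analyzed in~\cite{CLT05,XZZ06}. Erath and Praetorius proved linear convergence and rate optimality, first for pure diffusion~\cite{EP16} and then for coercive convection-diffusion-reaction problems with a regular dual problem~\cite{EP19}. Their theorems rest on four restrictions:
\begin{itemize}
\item[(a)] a second D\"orfler criterion is imposed on the data oscillations;
\item[(b)] for optimal rates, this second marking is assumed to enlarge the marked sets by at most a fixed factor;
\item[(c)] for optimal rates, $\theta$ is sufficiently small;
\item[(d)] the initial mesh is sufficiently fine.
\end{itemize}
As noted after the main theorem of~\cite{EP16}, even plain convergence was open without~(a).

\subsection{Contributions of the present work}
Theorem~\ref{thm:main} removes (a)--(d) and replaces rate optimality by instance optimality~\eqref{eq:instance}. It holds for $d=2,3$, for all $0<\theta<1$, and for well-posed problems that need be neither symmetric nor coercive. The only safeguard in the algorithm is that one largest element is refined whenever the linear system is singular. The number of steps in which the system is singular, or its solution is not quasi-optimal, is bounded independently of the right-hand side. Section~\ref{sec:examples} shows that such steps do occur and that $\theta=1$ must be excluded. The same results hold for linear finite elements (Theorem~\ref{thm:fem}). Throughout, linear systems are solved exactly, and complexity is measured by the number of elements.

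The proof has three parts. First, we write the FVM as a Galerkin method with an additional piecewise constant flux, which changes little where the mesh does not change. This gives a sublinear bound on sums over consecutive steps, and such bounds suffice for linear convergence, as in~\cite{Fei22}.

Second, we localize the estimator by a multilevel argument. This controls the effect of coarse elements, and it gives a form of the \emph{estimator concentration} introduced in~\cite{DS26}. As there, we use a locally supported representative of the Galerkin increment and a best $n$-term estimate. The concentration property of~\cite{DS26} counts the elements added by a refinement, whereas we need to count only the coarse elements that are refined.

Third, we compare $\TT_\ell$ not with the overlay of $\TT_\ell$ and a competitor $\TT_\star$, as in~\cite{Ste07}, but only with the part of this overlay that the algorithm itself generates within the next $L$ steps. Each bisection in $\TT_\star$ is then charged at most $L$ times, which gives~\eqref{eq:instance}.

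\subsection{General notation}
We write $(\cdot,\cdot)_\omega$ and $\|\cdot\|_\omega$ for the scalar product and norm of $L^2(\omega)$, and omit $\omega=\Omega$. Constants, including those hidden in $\lesssim$ and $\simeq$, depend only on $\Omega$, the initial mesh, and the coefficients, unless further parameters are indicated. They never depend on the right-hand side $f$. Discrete quantities carry the index of their mesh.

\section{Model problem \& main results}

\subsection{Model problem}
Let $\Omega\subset\R^d$, $d=2,3$, be a bounded polyhedral Lipschitz domain with boundary $\Gamma$, and let $\TT_0$ be a conforming triangulation of $\Omega$ into closed simplices. For $f\in L^2(\Omega)$, consider
\begin{equation}\label{eq:model}
 \dv(-\A\nabla u+\bb u)+cu=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\Gamma.
\end{equation}
The matrix $\A$ is symmetric, uniformly positive definite, and Lipschitz continuous on each $T\in\TT_0$. Moreover, $\bb\in W^{1,\infty}(\Omega)^d$ and $c\in L^\infty(\Omega)$. For $v,w\in H^1_0(\Omega)$, put
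\begin{gather*}
 a(v,w):=(\A\nabla v,\nabla w),\qquad \enorm{v}^2:=a(v,v),\\
 \LL v:=\dv(\bb v)+cv,\qquad \cA(v,w):=a(v,w)+(\LL v,w).
\end{gather*}
Note that $\|\LL v\|\lesssim\enorm v$. We assume only that~\eqref{eq:model} with $f=0$ has no nonzero weak solution. By the Fredholm alternative, there is then a unique $u\in H^1_0(\Omega)$ with $\cA(u,w)=(f,w)$ for all $w\in H^1_0(\Omega)$, and
\begin{equation}\label{eq:infsup}
 \enorm v\lesssim\sup_{w\in H^1_0(\Omega)\setminus\{0\}}\frac{\cA(v,w)}{\enorm w}\qquad\text{for all }v\in H^1_0(\Omega).
\end{equation}
The problem of~\cite{EP16} is the case $\bb=0$, $c=0$.

\subsection{Triangulations}
NVB splits a simplex into two children of equal volume, so the descendants of the elements of $\TT_0$ form a binary forest. As usual, $\TT_0$ is labeled according to the matching condition of~\cite{BDD04,Ste08}. This condition is combinatorial and does not restrict the mesh-size; for $d=2$ it can be dropped~\cite{KPP13}.

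Let $\T$ be the set of conforming triangulations that consist of simplices of the forest. For $\TT_\star\in\T$, let $\BB(\TT_\star)$ be the set of simplices that were bisected to generate $\TT_\star$, so that
\[
 \#\BB(\TT_\star)=\#\TT_\star-\#\TT_0 .
\]
We write $\TT_\diamond\le\TT_\star$ if $\BB(\TT_\diamond)\subseteq\BB(\TT_\star)$. For $\MM\subseteq\TT_\diamond$, the mesh $\refine(\TT_\diamond,\MM)$ is the least $\TT_\star\in\T$ with $\TT_\diamond\le\TT_\star$ and $\MM\subseteq\BB(\TT_\star)$. Let $h_T:=|T|^{1/d}$ and $h_\star|_T:=h_T$ for $T\in\TT_\star$. We use the following facts from~\cite{BDD04,Ste08,CKNS08,KPP13}.
\begin{itemize}
\item[(R1)] The meshes in $\T$ are uniformly shape regular. In particular, $\operatorname{diam}T\simeq h_T$, and each element touches boundedly many others, all of comparable size.
\item[(R2)] The uniform mesh $\widehat\TT_n$, obtained by $nd$ generations of bisection from $\TT_0$, belongs to $\T$. Its elements satisfy $h_T\simeq2^{-n}$.
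\item[(R3)] For $\TT,\TT'\in\T$, there are meshes $\TT\vee\TT'$ and $\TT\wedge\TT'$ in $\T$ whose sets of bisected simplices are $\BB(\TT)\cup\BB(\TT')$ and $\BB(\TT)\cap\BB(\TT')$, respectively. Each of their elements belongs to $\TT$ or to $\TT'$.
\item[(R4)] If $\TT_{k+1}=\refine(\TT_k,\MM_k)$ for all $k\ge0$, then $\#\TT_\ell-\#\TT_0\lesssim\sum_{k<\ell}\#\MM_k$ for all $\ell$.
\end{itemize}
The mesh $\TT\vee\TT'$ is the usual overlay. To obtain $\TT\wedge\TT'$, start from $\TT_0$ and repeatedly apply $\refine$ to the elements that lie in $\BB(\TT)\cap\BB(\TT')$. By the minimality of $\refine$, all iterates stay below $\TT$ and $\TT'$, so the process ends at $\TT\wedge\TT'$.

\subsection{Dual mesh}
For a node $z$ of $\TT_\star$, let $\varphi_z$ be its hat function. The barycentric box of $z$ is
\[
 V_z:=\{x\in\overline\Omega:\ \varphi_z(x)\ge\varphi_{z'}(x)\text{ for all nodes }z'\}.
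\]
These boxes form the dual mesh of~\cite{EP16}. Each facet is divided into $d$ parts of equal measure by the boxes of its vertices. We denote the set of interior facets by $\FF_\star^\Omega$.

\subsection{Vertex-centered finite volume method (FVM)}
Let $X_\star\subset H^1_0(\Omega)$ be the space of continuous $\TT_\star$-piecewise affine functions that vanish on $\Gamma$. An FVM solution is a function $u_\star\in X_\star$ with
\begin{equation}\label{eq:fvm}
 \int_{\partial V_z}(-\A\nabla u_\star+\bb u_\star)\cdot\nf\,ds+\int_{V_z}cu_\star\,dx=\int_{V_z}f\,dx
 \quad\text{for all interior nodes }z,
\end{equation}
where $\nf$ is the outer unit normal. This is a square linear system, which may be singular.

\subsection{Weighted-residual error estimator}
For $v\in X_\star$, let
\[
 R_\star(v):=f+\dv_\star\A\nabla v-\LL v,
\]
where $\dv_\star$ is the elementwise divergence. On $F\in\FF_\star^\Omega$, let $J_\star(v)$ be the sum of the outer normal components of $\A\nabla v$ from the two adjacent elements. With $\Pi_\star$ the integral mean on elements and facets, define
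\begin{align*}
 \eta_\star(T,v)^2&:=h_T^2\|R_\star(v)\|_T^2+h_T\|J_\star(v)\|_{\partial T\setminus\Gamma}^2,\\
 \osc_\star(T,v)^2&:=h_T^2\|(1-\Pi_\star)R_\star(v)\|_T^2+h_T\|(1-\Pi_\star)J_\star(v)\|_{\partial T\setminus\Gamma}^2 .
\end{align*}
For $\UU\subseteq\TT_\star$, put $\eta_\star(\UU,v)^2:=\sum_{T\in\UU}\eta_\star(T,v)^2$. We omit $\UU$ if $\UU=\TT_\star$, and we omit $v$ if $v=u_\star$. The same conventions apply to $\osc_\star$. The total error
\[
 E_\star:=\min_{v\in X_\star}\big(\enorm{u-v}+\osc_\star(v)\big)
\]
is defined on every mesh, whether or not~\eqref{eq:fvm} is solvable.

The next proposition is known for coercive problems~\cite{CLT05,EP16,EP19}. We prove it in the present setting in Sections~\ref{sec:flux} and~\ref{sec:comparison}.

\begin{proposition}\label{prop:basic}
{\rm(i)} On every $\TT_\star\in\T$, every FVM solution satisfies
\[
 E_\star\le\enorm{u-u_\star}+\osc_\star\simeq\eta_\star .
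\]
{\rm(ii)} There is $H_0>0$ such that, if $\|h_\star\|_{L^\infty(\Omega)}<H_0$, then~\eqref{eq:fvm} is uniquely solvable and $\eta_\star\simeq E_\star$.
\end{proposition}

\subsection{Adaptive algorithm \& main result}
The algorithm uses one marking criterion only.

\begin{algorithm}\label{alg}
{\bfseries Input:} The mesh $\TT_0$ and parameters $0<\theta\le1$ and $\Cmark\ge1$.\\
{\bfseries Loop:} For $\ell=0,1,2,\dots$, do the following.
\begin{itemize}
\item[\rm(i)] If the system~\eqref{eq:fvm} on $\TT_\ell$ is singular, let $\MM_\ell$ consist of one element of maximal size and go to~{\rm(v)}.
\item[\rm(ii)] Compute $u_\ell$ from~\eqref{eq:fvm}.
\item[\rm(iii)] Compute $\eta_\ell(T)$ for all $T\in\TT_\ell$.
\item[\rm(iv)] Choose $\MM_\ell\subseteq\TT_\ell$ with
\begin{equation}\label{eq:doerfler}
 \theta\,\eta_\ell^2\le\eta_\ell(\MM_\ell)^2,
\end{equation}
such that $\#\MM_\ell$ is at most $\Cmark$ times the least cardinality of a set with this property.
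\item[\rm(v)] Put $\TT_{\ell+1}:=\refine(\TT_\ell,\MM_\ell)$.
\end{itemize}
{\bfseries Output:} The meshes $\TT_\ell$ and, whenever the system is regular, $u_\ell$ and $\eta_\ell$.
\end{algorithm}

\begin{theorem}\label{thm:main}
For every $0<\theta\le1$, Algorithm~\ref{alg} has the following properties.
\begin{itemize}
\item[\rm(i)] \emph{Quasi-optimality of the computed solutions.} There is a set $\EE\subset\N_0$ with $\#\EE\le N_{\rm exc}$ such that, for all $\ell\notin\EE$, the system~\eqref{eq:fvm} is regular and
\[
 \enorm{u-u_\ell}+\osc_\ell+\eta_\ell\le C_{\rm tot}\,E_\ell .
\]
If $\|h_0\|_{L^\infty(\Omega)}<H_0$, one can take $\EE=\emptyset$.
\item[\rm(ii)] \emph{Linear convergence.} For all $\ell,n\in\N_0$,
\[
 E_{\ell+n}\le C_{\rm lin}\,q_{\rm lin}^n\,E_\ell .
\]
\item[\rm(iii)] \emph{Instance optimality.} If $\theta<1$, then~\eqref{eq:instance} holds for all $\ell\in\N_0$ and all $\TT_\star\in\T$.
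\end{itemize}
The constants $N_{\rm exc},C_{\rm tot},C_{\rm lin}>0$ and $0<q_{\rm lin}<1$ depend only on $\Omega$, $\TT_0$, the coefficients, and $\theta$. The constant $\Copt\ge1$ depends in addition on $\Cmark$.
\end{theorem}

Let $\T_N:=\{\TT_\star\in\T:\#\TT_\star-\#\TT_0\le N\}$ and, for $s>0$,
\[
 \|u\|_{\mathbb A_s}:=\sup_{N\in\N_0}\ \min_{\TT_\star\in\T_N}(N+1)^sE_\star .
\]

\begin{corollary}\label{cor:rates}
Let $0<\theta<1$. There is $C\ge1$, with the same dependencies as $\Copt$, such that for all $s>0$
\[
 C^{-s}\|u\|_{\mathbb A_s}\le\sup_{\ell\in\N_0}(\#\TT_\ell-\#\TT_0+1)^sE_\ell\le C^{1+s}\|u\|_{\mathbb A_s}.
\]
\end{corollary}

\begin{remark}
{\rm(i)} On a fine initial mesh, step~{\rm(i)} of the algorithm is never active and $\eta_\star\simeq E_\star$ for all $\TT_\star\in\T$. Linear convergence, instance optimality, and optimal rates then hold for $\eta_\ell$, and the approximation classes are those of~\cite{EP16}.

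{\rm(ii)} Parts {\rm(i)--(ii)} of Theorem~\ref{thm:main} do not use the minimality of $\MM_\ell$, so they also cover the algorithms of~\cite{EP16,EP19}. Under assumption~{\rm(b)} of the introduction, those algorithms are instances of Algorithm~\ref{alg} with a larger $\Cmark$.
\end{remark}

\begin{theorem}\label{thm:fem}
Proposition~\ref{prop:basic}, Theorem~\ref{thm:main}, and Corollary~\ref{cor:rates} remain true if~\eqref{eq:fvm} is replaced by the Galerkin equations $\cA(u_\star,w)=(f,w)$ for all $w\in X_\star$.
\end{theorem}

\section{Proofs}

\subsection{Auxiliary results}
For square integrable functions $R$ on $\Omega$ and $J$ on the interior facets of $\TT_\star$, write
\[
 \langle R,J;w\rangle_\star:=(R,w)-\sum_{F\in\FF_\star^\Omega}(J,w)_F .
\]
Elementwise integration by parts shows
\begin{equation}\label{eq:residual}
 \cA(u-v,w)=\langle R_\star(v),J_\star(v);w\rangle_\star\qquad\text{for all }v\in X_\star,\ w\in H^1_0(\Omega).
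\end{equation}
Testing~\eqref{eq:residual} with bubble functions gives the standard efficiency estimate~\cite{Ver13}, which needs no discrete equation:
\begin{equation}\label{eq:efficient}
 \eta_\star(v)\lesssim\enorm{u-v}+\osc_\star(v)\qquad\text{for all }v\in X_\star .
\end{equation}
The trace inequality $\|w\|_{\partial T}^2\lesssim h_T^{-1}\|w\|_T^2+\|w\|_T\|\nabla w\|_T$ and the Cauchy--Schwarz inequality give, for $w\in H^1_0(\Omega)$,
\begin{equation}\label{eq:cs}
 \langle R,J;w\rangle_\star^2\lesssim
 \Big(\sum_{T\in\TT_\star}h_T^2\|R\|_T^2+h_T\|J\|_{\partial T\setminus\Gamma}^2\Big)
 \Big(\|h_\star^{-1}w\|^2+\|h_\star^{-1}w\|\,\|\nabla w\|\Big).
\end{equation}

Let $p_K$ be the $L^2(K)$-orthogonal projection onto the affine functions. For each interior node $z$, choose an element $K_z\in\TT_\star$ containing $z$, and define $I_\star:L^2(\Omega)\to X_\star$ by
\[
 (I_\star w)(z):=(p_{K_z}w)(z).
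\]
Put $e_K(w):=\min_{p\text{ affine}}\|\nabla(w-p)\|_K$. The following estimate is essentially due to Veeser~\cite{Vee16}.

\begin{lemma}\label{lem:interp}
For every choice of the $K_z$, all $w\in H^1_0(\Omega)$, and all $T\in\TT_\star$,
\[
 h_T^{-2}\|w-I_\star w\|_T^2+\|\nabla(w-I_\star w)\|_T^2\lesssim\sum_{K\in\TT_\star,\ K\cap T\ne\emptyset}e_K(w)^2 .
\]
In particular, $\|h_\star^{-1}(w-I_\star w)\|+\enorm{w-I_\star w}\lesssim\enorm w$.
\end{lemma}

\begin{proof}
The Poincar\'e, inverse, and trace inequalities give
\begin{equation}\label{eq:local}
 h_K^{-1}\|w-p_Kw\|_K+\|\nabla(w-p_Kw)\|_K+h_K^{-1/2}\|w-p_Kw\|_{\partial K}\lesssim e_K(w).
\end{equation}
Let $z$ be a vertex of $T$. If $K$ and $K'$ share a facet containing $z$, then~\eqref{eq:local} and scaling on that facet yield
\[
 |(p_Kw-p_{K'}w)(z)|\lesssim h_T^{1-d/2}\big(e_K(w)+e_{K'}(w)\big).
\]
If $K$ has a facet on $\Gamma$ containing $z$, then likewise $|(p_Kw)(z)|\lesssim h_T^{1-d/2}e_K(w)$. Since $\Omega$ is Lipschitz, the elements containing $z$ are connected through facets containing $z$. If $z\in\Gamma$, one of them has a facet on $\Gamma$ containing $z$. In both cases,
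\[
 |(p_Tw-I_\star w)(z)|\lesssim h_T^{1-d/2}\sum_{K\ni z}e_K(w).
\]
Scaling on $T$ and~\eqref{eq:local} finish the proof.
\end{proof}

\subsection{Ritz projection \& total error}
Let $U_\star\in X_\star$ be the $a$-orthogonal projection of $u$. It is the FEM solution for the operator $-\dv\A\nabla$ and the load $f-\LL u\in L^2(\Omega)$, and it exists on every mesh. For $v\in X_\star$, put $\widetilde R_\star(v):=f-\LL u+\dv_\star\A\nabla v$ and
\begin{align*}
 \mu_\star(T,v)^2&:=h_T^2\|\widetilde R_\star(v)\|_T^2+h_T\|J_\star(v)\|_{\partial T\setminus\Gamma}^2,\\
 \nu_\star(T,v)^2&:=h_T^2\|\dv_\star\A\nabla v\|_T^2+h_T\|J_\star(v)\|_{\partial T\setminus\Gamma}^2 .
\end{align*}
Sums over subsets are denoted as for $\eta_\star$. In $\mu_\star$, we omit the argument $v$ if $v=U_\star$. Each $\nu_\star(\UU,\cdot)$ is a seminorm. Since $\nabla v$ is piecewise constant and $\A$ is piecewise Lipschitz, the triangle inequality and scaling give, for $v,w\in X_\star$ and $\UU\subseteq\TT_\star$,
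\begin{align}
 |\mu_\star(\UU,v)-\mu_\star(\UU,w)|&\le\nu_\star(\UU,v-w)\lesssim\enorm{v-w},\label{eq:stab}\\
 |\eta_\star(\UU,v)-\mu_\star(\UU,v)|&\lesssim\max_{T\in\UU}h_T\,\enorm{u-v}.\label{eq:etamu}
\end{align}
Let $\TT_\diamond\le\TT_\star$, $v\in X_\diamond$, and $K\in\TT_\diamond$. Then $J_\star(v)$ vanishes inside $K$. Hence, if all elements of $\UU\subseteq\TT_\star$ are contained in $K$,
\begin{equation}\label{eq:sub}
 \mu_\star(\UU,v)^2\le\max_{T\in\UU}\frac{h_T}{h_K}\ \mu_\diamond(K,v)^2,
\end{equation}
with equality if $\UU=\{K\}$. With $\kappa:=1-2^{-1/d}$, summation gives
\begin{equation}\label{eq:red}
 \mu_\star(v)^2\le\mu_\diamond(v)^2-\kappa\,\mu_\diamond(\TT_\diamond\setminus\TT_\star,v)^2 .
\end{equation}
Both~\eqref{eq:sub} and~\eqref{eq:red} also hold for $\nu$ in place of $\mu$; cf.~\cite{CKNS08}.

Part~(iii) of the next lemma is a relative of the lower diamond estimate of~\cite{DKS16}.

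\begin{lemma}\label{lem:mu}
For all $\TT_\diamond,\TT_\star\in\T$, the following hold.
\begin{itemize}
\item[\rm(i)] $\enorm{u-U_\star}\lesssim\mu_\star\simeq E_\star$.
\item[\rm(ii)] If $\TT_\diamond\le\TT_\star$, then $\mu_\star\lesssim\mu_\diamond$.
\item[\rm(iii)] The mesh $\TT_\wedge:=\TT_\diamond\wedge\TT_\star$ satisfies $\mu_\wedge\lesssim\mu_\diamond+\mu_\star$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $e:=u-U_\star$, we have
\[
 \enorm e^2=a(e,e-I_\star e)=\langle\widetilde R_\star(U_\star),J_\star(U_\star);e-I_\star e\rangle_\star .
\]
So~\eqref{eq:cs} and Lemma~\ref{lem:interp} give $\enorm e\lesssim\mu_\star$. By~\eqref{eq:etamu}, $E_\star\le\enorm e+\eta_\star(U_\star)\lesssim\mu_\star$. Conversely, every $v\in X_\star$ satisfies $\enorm{U_\star-v}\le\enorm{u-v}$. Hence~\eqref{eq:stab}, \eqref{eq:etamu}, and~\eqref{eq:efficient} yield
\[
 \mu_\star\lesssim\mu_\star(v)+\enorm{u-v}\lesssim\eta_\star(v)+\enorm{u-v}\lesssim\enorm{u-v}+\osc_\star(v).
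\]

(ii) By~\eqref{eq:stab}, \eqref{eq:red}, and~(i),
\[
 \mu_\star\lesssim\mu_\star(U_\diamond)+\enorm{U_\star-U_\diamond}\le\mu_\diamond+\enorm{u-U_\diamond}\lesssim\mu_\diamond .
\]

(iii) Every element of $\TT_\wedge$ lies in $\TT_\diamond$ or in $\TT_\star$. Therefore, Lemma~\ref{lem:interp} and~(i) show
\[
 \enorm{u-U_\wedge}^2\lesssim\sum_{K\in\TT_\wedge}e_K(u)^2\lesssim\enorm{u-U_\diamond}^2+\enorm{u-U_\star}^2\lesssim\mu_\diamond^2+\mu_\star^2 .
\]
For the same reason, the equality case of~\eqref{eq:sub} gives $\mu_\wedge\le\mu_\diamond(U_\wedge)+\mu_\star(U_\wedge)$. By~\eqref{eq:stab}, this sum is $\lesssim\mu_\diamond+\mu_\star+\enorm{u-U_\wedge}$.
\end{proof}

\subsection{FVM as a perturbed Galerkin method}\label{sec:flux}
Put $\rho(x):=x-z$ for $x\in V_z$. This defines $\rho$ almost everywhere on each element and each facet, and its restriction to $T\in\TT_\star$ depends only on $T$. Define a piecewise constant vector field, linear in $(R,J)$, by
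\[
 G_\star(R,J)|_T:=\frac1{|T|}\Big(\int_TR\,\rho\,dx-\frac12\int_{\partial T\setminus\Gamma}J\,\rho\,ds\Big).
\]
The barycenter of a facet $F$ is the mean of its vertices, so $\int_F\rho\,ds=0$. Since $|\rho|\lesssim h_T$ on $T$, it follows that
\begin{equation}\label{eq:G}
 \|G_\star(R,J)\|_T^2\lesssim h_T^2\|R\|_T^2+h_T\|(1-\Pi_\star)J\|_{\partial T\setminus\Gamma}^2 .
\end{equation}

\begin{lemma}\label{lem:flux}
Every FVM solution satisfies
\[
 \cA(u-u_\star,w)=\big(G_\star(R_\star(u_\star),J_\star(u_\star)),\nabla w\big)\qquad\text{for all }w\in X_\star .
\]
\end{lemma}

\begin{proof}
Abbreviate $R:=R_\star(u_\star)$ and $J:=J_\star(u_\star)$. By the divergence theorem on the sets $T\cap V_z$, equation~\eqref{eq:fvm} is equivalent to
\[
 \int_{V_z}R\,dx=\sum_{F\in\FF_\star^\Omega}\int_{F\cap V_z}J\,ds .
\]
Hence $\langle R,J;w^*\rangle_\star=0$ for the function $w^*$ that equals $w(z)$ on each box $V_z$. On each element $T$ and on its facets, $w-w^*=\nabla w|_T\cdot\rho$. Split each facet integral equally between the two adjacent elements. Then~\eqref{eq:residual} gives
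\[
 \cA(u-u_\star,w)=\langle R,J;w-w^*\rangle_\star=(G_\star(R,J),\nabla w).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:basic}{\rm(i)}]
For $w\in H^1_0(\Omega)$, split $w=(w-I_\star w)+I_\star w$. Apply~\eqref{eq:residual} and~\eqref{eq:cs} to the first part, and Lemma~\ref{lem:flux} and~\eqref{eq:G} to the second. With Lemma~\ref{lem:interp}, this gives $\cA(u-u_\star,w)\lesssim\eta_\star\enorm w$. By~\eqref{eq:infsup}, $\enorm{u-u_\star}\lesssim\eta_\star$. The rest follows from $\osc_\star\le\eta_\star$ and~\eqref{eq:efficient}.
\end{proof}

For $g\in L^2(\Omega)^d$, let $Y_\star g\in X_\star$ solve $a(Y_\star g,w)=(g,\nabla w)$ for all $w\in X_\star$. Then $\enorm{Y_\star g}\lesssim\|g\|$. On every mesh, we define
\begin{equation}\label{eq:D}
 \begin{gathered}
 g_\star:=G_\star(\widetilde R_\star(U_\star),J_\star(U_\star)),\qquad D_\star:=Y_\star g_\star,\\
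 \zeta_\star(\UU):=\mu_\star(\UU)+\nu_\star(\UU,D_\star).
 \end{gathered}
\end{equation}
The function $U_\star-D_\star$ will serve as a substitute for $u_\star$. By~\eqref{eq:G} and~\eqref{eq:stab},
\begin{equation}\label{eq:Dbound}
 \|g_\star\|_T\lesssim\mu_\star(T),\qquad \enorm{D_\star}\lesssim\mu_\star,\qquad \zeta_\star(\TT_\star)\lesssim\mu_\star .
\end{equation}

\subsection{Localization of discrete solutions}
The solution operator $Y_\star$ is nonlocal. The following proposition shows that its output is nevertheless nearly local when measured by $\nu_\star$.

\begin{proposition}\label{prop:loc}
For every $\eps>0$, there are $C_\eps,H_\eps>0$ such that the following hold on every $\TT_\star\in\T$.
\begin{itemize}
\item[\rm(i)] If $g\in L^2(\Omega)^d$ vanishes outside $m$ elements of $\TT_\star$, then there is $\RR\subseteq\TT_\star$ with
\[
 \#\RR\le C_\eps m\qquad\text{and}\qquad\nu_\star(\TT_\star\setminus\RR,Y_\star g)\le\eps\|g\|.
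\]
\item[\rm(ii)] Let $g\in L^2(\Omega)^d$ and $\psi\in L^2(\Omega)$. If $y\in X_\star$ satisfies $a(y,w)=(g,\nabla w)+(\psi,w)$ for all $w\in X_\star$, then
\[
 \nu_\star(\{T\in\TT_\star:h_T<H_\eps\},y)\le\eps\big(\|h_\star^{-1}g\|+\|\psi\|\big).
\]
\end{itemize}
\end{proposition}

The proof uses a multilevel frame of BPX type~\cite{BPX90,CNX12} and a Richardson iteration with truncated matrices, as in adaptive wavelet methods~\cite{CDD02,Ste03}. We prove the properties that we need.

Fix $\TT_\star$ and put $\TT^n:=\TT_\star\wedge\widehat\TT_n$ for $n\in\N_0$. These meshes increase from $\TT_0$ to $\TT_\star$. All elements of $\TT^n$ satisfy $h_T\gtrsim2^{-n}$, and those of $\TT^n\setminus\TT_\star$ satisfy $h_T\simeq2^{-n}$. Let $\Lambda_n$ consist of the pairs $\lambda=(n,z)$, where $z$ is an interior node of $\TT^n$ that, if $n\ge1$, lies in no element of $\TT^{n-1}\cap\TT_\star$. We call $n$ the level of $\lambda$. The set $\Lambda:=\bigcup_n\Lambda_n$ is finite.

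Let $\phi_\lambda\in X_\star$ be $2^{n(d/2-1)}$ times the hat function of $z$ on $\TT^n$, and let $\omega_\lambda$ be its support. Then $\omega_\lambda$ consists of elements of $\TT^n$ of size $\simeq2^{-n}$, and supports of the same level have bounded overlap. By~(R1), every $T\in\TT_\star$ that meets $\omega_\lambda$ satisfies $h_T\lesssim2^{-n}$.

Define $S:\R^\Lambda\to X_\star$ by $S\xx:=\sum_\lambda x_\lambda\phi_\lambda$. Write $\xx_n$ for the part of $\xx$ on level $n$, and $|\cdot|$ for the Euclidean norm. Scaling shows
\begin{equation}\label{eq:scaling}
 \|\nabla\phi_\lambda\|_{L^\infty(\Omega)}\lesssim2^{nd/2}\quad(\lambda\in\Lambda_n),\qquad
 \enorm{S\xx_n}\lesssim2^n\|S\xx_n\|\simeq|\xx_n| .
\end{equation}
The adjoint of $S$ with respect to $a$ is $S^*v=(a(v,\phi_\lambda))_{\lambda\in\Lambda}$. Let $M:=S^*S$, and let $M_j$ be obtained from $M$ by setting to zero all entries whose two levels differ by more than $j$.

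\begin{lemma}\label{lem:frame}
In the spectral norm, $\|M\|\lesssim1$ and $\|M-M_j\|\lesssim2^{-j/2}$. The spectrum of $SS^*:X_\star\to X_\star$ lies in an interval $[\alpha,\beta]\subset(0,\infty)$ that is independent of $\TT_\star$.
\end{lemma}

\begin{proof}
\step1 Let $m\le n$, $v:=S\xx_m$, and $w:=S\xx'_n$. Then $v$ is piecewise affine on $\widehat\TT_m$. Integrate by parts on this mesh and apply~\eqref{eq:cs}, \eqref{eq:stab}, and~\eqref{eq:scaling} to get
\[
 |a(v,w)|\lesssim\enorm v\,\big(4^m\|w\|^2+2^m\|w\|\,\|\nabla w\|\big)^{1/2}\lesssim2^{-(n-m)/2}|\xx_m|\,|\xx'_n| .
\]
Summation over the levels with Young's convolution inequality proves both matrix bounds, and hence the upper spectral bound.

\step2 Let $v\in X_\star$, extended by zero to $\R^d$. Let $I^n$ be the operator of Lemma~\ref{lem:interp} on $\TT^n$, with $K_z\in\TT^n\cap\TT_\star$ whenever such a choice is possible. Then $I^nv=v$ on all elements of $\TT^n\cap\TT_\star$. We claim that
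\begin{equation}\label{eq:besov}
 \sum_{n\ge0}4^n\|v-I^nv\|^2\lesssim\enorm v^2 .
\end{equation}
For $T\in\TT^n\setminus\TT_\star$, let $B_T$ be a ball of radius $\simeq2^{-n}$ that contains all elements of $\TT^n$ touching $T$. We center it at a vertex of $T$, chosen on $\Gamma$ if possible. We first show
\begin{equation}\label{eq:ball}
 \|v-I^nv\|_T\lesssim\min_{p\text{ affine}}\|v-p\|_{B_T}.
\end{equation}
By scaling, $\|I^nw\|_T\lesssim\|w\|_{B_T}$ for all $w\in L^2(\R^d)$. If $T$ has no vertex on $\Gamma$, then $I^np=p$ on $T$, and~\eqref{eq:ball} follows. Otherwise, $B_T\setminus\Omega$ contains a ball of radius $\simeq2^{-n}$, since $\Omega$ is Lipschitz. Then
\[
 \|p\|_{B_T}\lesssim\|p\|_{B_T\setminus\Omega}\le\|v-p\|_{B_T},
\]
so $\|v\|_{B_T}\lesssim\|v-p\|_{B_T}$, and~\eqref{eq:ball} follows again.

Let $v^{[n]}$ be obtained from $v$ by restricting its Fourier transform $\hat v$ to $|\xi|\le2^n$. By the Bramble--Hilbert lemma, the right-hand side of~\eqref{eq:ball} is
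\[
 \lesssim\|v-v^{[n]}\|_{B_T}+4^{-n}\|D^2v^{[n]}\|_{B_T}.
\]
For fixed $n$, the balls have bounded overlap. By Plancherel's theorem, the sum in~\eqref{eq:besov} is therefore
\[
 \lesssim\int_{\R^d}\Big(\sum_{n:\,2^n<|\xi|}4^n+\sum_{n:\,2^n\ge|\xi|}4^{-n}|\xi|^4\Big)|\hat v|^2\,d\xi
 \lesssim\int_{\R^d}|\xi|^2|\hat v|^2\,d\xi\simeq\enorm v^2 .
\]

\step3 Put $v_0:=I^0v$ and $v_n:=I^nv-I^{n-1}v$ for $n\ge1$, so that $v=\sum_nv_n$. For $n\ge1$, the function $v_n$ vanishes on the elements of $\TT^{n-1}\cap\TT_\star$. Hence $v_n=S\xx_n$ for some $\xx_n$ supported in $\Lambda_n$, and the same holds for $n=0$. By~\eqref{eq:scaling} and~\eqref{eq:besov}, $v=S\xx$ with $|\xx|\lesssim\enorm v$. Consequently,
\[
 \enorm v^2=\xx\cdot S^*v\lesssim\enorm v\,|S^*v| .
\]
Since $|S^*v|^2=a(SS^*v,v)$, this is the lower spectral bound.
\end{proof}

\begin{lemma}\label{lem:core}
For every $\eps>0$, there is $C'_\eps>0$ with the following property. Let $y\in X_\star$ and $\rr:=S^*y$. Let $\Lambda'\subseteq\Lambda$ contain only indices of level at most $n'$, and let $\rr'$ equal $\rr$ on $\Lambda'$ and vanish elsewhere. Then there is $\RR\subseteq\TT_\star$ with $\#\RR\le C'_\eps\,\#\Lambda'$ and $h_T\ge2^{-n'}/C'_\eps$ for all $T\in\RR$, such that
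\[
 \nu_\star(\TT_\star\setminus\RR,y)\lesssim\eps\enorm y+|\rr-\rr'| .
\]
The hidden constant does not depend on $\eps$.
\end{lemma}

\begin{proof}
\step1 For $k\in\N$, let $P(t):=\beta^{-1}\sum_{i=0}^{k-1}(1-t/\beta)^i$. Then $1-tP(t)=(1-t/\beta)^k$, and $0\le P\le1/\alpha$ on $[\alpha,\beta]$. Since $P(SS^*)S=SP(M)$,
\[
 y=(1-SS^*/\beta)^ky+P(SS^*)S(\rr-\rr')+SP(M)\rr' .
\]
For $j\in\N$, put $\xx:=P(M_j)\rr'$. Lemma~\ref{lem:frame} and $|\rr'|\lesssim\enorm y$ give a constant $c_k$, independent of $j$, such that
\begin{equation}\label{eq:richardson}
 |\xx|\le c_k\enorm y,\qquad
 \enorm{y-S\xx}\lesssim\big((1-\alpha/\beta)^k+c_k2^{-j/2}\big)\enorm y+|\rr-\rr'| .
\end{equation}
Each column of $M_j$ has $\lesssim2^{jd}$ nonzero entries. Hence $\xx$ has at most $C(k,j)\,\#\Lambda'$ nonzero entries, all of level at most $n'+kj$.

\step2 Let $\RR$ consist of all $T\in\TT_\star$ for which there is $\lambda=(n,z)$ with
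\[
 x_\lambda\ne0,\qquad T\cap\omega_\lambda\ne\emptyset,\qquad h_T\ge2^{-n-j}.
\]
Each $\lambda$ contributes $\lesssim2^{jd}$ elements. So $\RR$ has the asserted cardinality and element sizes, with a constant depending on $k$ and $j$.

For $i\in\mathbb Z$, let $\UU_i:=\{T\in\TT_\star\setminus\RR:2^{-i-1}\le h_T<2^{-i}\}$. By the definition of $\RR$, we have $\nu_\star(\UU_i,S\xx_n)=0$ unless $n\le i-j$. The function $S\xx_n$ is piecewise affine on $\TT^n$, whose elements have size $\gtrsim2^{-n}$. Thus~\eqref{eq:sub} for $\nu$, together with~\eqref{eq:stab} on $\TT^n$ and~\eqref{eq:scaling}, gives
\[
 \nu_\star(\UU_i,S\xx_n)\lesssim2^{-(i-n)/2}|\xx_n| .
\]
By Young's convolution inequality,
\begin{equation}\label{eq:tail}
 \nu_\star(\TT_\star\setminus\RR,S\xx)^2\lesssim\sum_i\Big(\sum_{n\le i-j}2^{-(i-n)/2}|\xx_n|\Big)^2\lesssim2^{-j}|\xx|^2 .
\end{equation}
Choose $k$ with $(1-\alpha/\beta)^k\le\eps$, and then $j$ with $c_k2^{-j/2}\le\eps$. The claim follows from~\eqref{eq:stab}, \eqref{eq:richardson}, and~\eqref{eq:tail}.
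\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
It suffices to prove both estimates with $\lesssim$ in place of $\le$, with hidden constants independent of $\eps$.

(i) We may assume $m\ge1$. For $y:=Y_\star g$, we have $r_\lambda=(g,\nabla\phi_\lambda)$. On a fixed $T\in\TT_\star$, at most $d+1$ functions of level $n$ are nonzero, and none unless $2^nh_T\lesssim1$. By~\eqref{eq:scaling},
\[
 \sum_\lambda|(g,\nabla\phi_\lambda)_T|\lesssim\|g\|_T\sum_{n:\,2^nh_T\lesssim1}(2^nh_T)^{d/2}\lesssim\|g\|_T .
\]
Hence $\sum_\lambda|r_\lambda|\lesssim m^{1/2}\|g\|$. Let $\Lambda'$ index the $N:=\lceil\eps^{-2}m\rceil$ entries of $\rr$ of largest modulus, or all entries if there are fewer. Then
\[
 |\rr-\rr'|^2\le N^{-1}\Big(\sum_\lambda|r_\lambda|\Big)^2\lesssim\eps^2\|g\|^2,
\]
and Lemma~\ref{lem:core} gives the claim.

(ii) Put $Z:=\|h_\star^{-1}g\|+\|\psi\|$, so that $\enorm y\lesssim Z$. For $\lambda\in\Lambda_n$, we have $h_\star\lesssim2^{-n}$ on $\omega_\lambda$. Hence
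\[
 |r_\lambda|\lesssim2^{-n}\big(\|h_\star^{-1}g\|_{\omega_\lambda}+\|\psi\|_{\omega_\lambda}\big),
\]
and so $|\rr_n|\lesssim2^{-n}Z$. Fix $n'\in\N$ with $2^{-n'}\le\eps$, and let $\Lambda'$ consist of all indices of level at most $n'$. Then $|\rr-\rr'|\lesssim\eps Z$. The set $\RR$ of Lemma~\ref{lem:core} contains no element with $h_T<H_\eps:=2^{-n'}/C'_\eps$, which proves the claim.
\end{proof}

\subsection{Comparison on small elements}\label{sec:comparison}
On small elements, the FVM indicators are controlled by $\zeta_\star$, however coarse the rest of the mesh may be.

\begin{proposition}\label{prop:compare}
For every $\eps>0$, there is $H(\eps)>0$ such that every FVM solution on every $\TT_\star\in\T$ satisfies
\[
 \eta_\star(\UU)\le\zeta_\star(\UU)+\eps\,\eta_\star\qquad\text{for all }\UU\subseteq\{T\in\TT_\star:h_T<H(\eps)\}.
\]
\end{proposition}

\begin{proof}
Put $e:=u-u_\star$ and $v:=u_\star-U_\star$. By Proposition~\ref{prop:basic}(i), $\enorm v\le\enorm e\lesssim\eta_\star$. Let $y:=U_\star-D_\star-u_\star$. For $w\in X_\star$, we have $a(U_\star-u_\star,w)=\cA(e,w)-(\LL e,w)$. Lemma~\ref{lem:flux} and~\eqref{eq:D} therefore show
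\[
 a(y,w)=(g,\nabla w)-(\LL e,w),\qquad\text{where }g:=G_\star\big(\LL e+\dv_\star\A\nabla v,\ J_\star(v)\big).
\]
On each element $K$, the matrix $\A$ differs from its mean by $O(h_K)$, and $\nabla v$ is constant. As in~\cite{EP16}, this gives
\[
 h_T\|(1-\Pi_\star)J_\star(v)\|_{\partial T\setminus\Gamma}^2\lesssim h_T^2\sum_{K\cap T\ne\emptyset}\|\nabla v\|_K^2 .
\]
With~\eqref{eq:G}, we obtain $\|h_\star^{-1}g\|+\|\LL e\|\lesssim\enorm e+\enorm v\lesssim\eta_\star$. By~\eqref{eq:etamu} and~\eqref{eq:stab},
\[
 \eta_\star(\UU)\le\mu_\star(\UU)+\nu_\star(\UU,D_\star)+\nu_\star(\UU,y)+C\max_{T\in\UU}h_T\ \eta_\star .
\]
By Proposition~\ref{prop:loc}(ii), the last two terms sum to at most $\eps\eta_\star$ if $H(\eps)$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:basic}{\rm(ii)}]
Let $H_0:=H(1/2)$. If $\|h_\star\|_{L^\infty(\Omega)}<H_0$, then Proposition~\ref{prop:compare} with $\UU=\TT_\star$, \eqref{eq:Dbound}, and Lemma~\ref{lem:mu}(i) give $\eta_\star\lesssim E_\star$ for every FVM solution. For $f=0$, we have $u=0$ and $E_\star=0$, so $u_\star=0$ by part~(i). Hence the square system~\eqref{eq:fvm} is regular.
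\end{proof}

\subsection{Linear convergence}
The next lemma replaces quasi-orthogonality. It holds for any marking.

\begin{lemma}\label{lem:window}
Let $\TT_\ell\le\TT_{\ell+1}\le\dots\le\TT_{\ell+N}$ be meshes in $\T$, where $N\ge1$, and put $\RR_k:=\TT_k\setminus\TT_{k+1}$. Then
\[
 \sum_{k=\ell}^{\ell+N-1}\zeta_k(\RR_k)^2\lesssim N^{7/8}\mu_\ell^2 .
\]
\end{lemma}

\begin{proof}
All sums run over $k=\ell,\dots,\ell+N-1$. By Lemma~\ref{lem:mu}(ii) and~\eqref{eq:Dbound}, the quantities $\mu_k$, $\enorm{D_k}$, and $\nu_k(D_k)$ are $\lesssim\mu_\ell$ for $\ell\le k\le\ell+N$.

\step1 By the Pythagoras theorem and Lemma~\ref{lem:mu}(i),
\begin{equation}\label{eq:pyth}
 \sum_k\enorm{U_{k+1}-U_k}^2\le\enorm{u-U_\ell}^2\lesssim\mu_\ell^2 .
\end{equation}
By~\eqref{eq:red} and~\eqref{eq:stab},
\begin{equation}\label{eq:telescope}
 \kappa\,\mu_k(\RR_k)^2\le\mu_k^2-\mu_{k+1}(U_k)^2\le\mu_k^2-\mu_{k+1}^2+C\mu_\ell\,\enorm{U_{k+1}-U_k}.
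\end{equation}
Summation and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:sum1}
 \sum_k\mu_k(\RR_k)^2\lesssim N^{1/2}\mu_\ell^2 .
\end{equation}

\step2 Let $g'_k:=G_{k+1}(\widetilde R_{k+1}(U_k),J_{k+1}(U_k))$. By linearity, \eqref{eq:G}, and~\eqref{eq:stab},
\[
 \|g_{k+1}-g'_k\|\lesssim\enorm{U_{k+1}-U_k}.
\]
The fields $g'_k$ and $g_k$ coincide on the elements of $\TT_k\cap\TT_{k+1}$. On the remaining part of $\Omega$, both have norm $\lesssim\mu_k(\RR_k)$, by~\eqref{eq:G} and~\eqref{eq:sub}. Thus~\eqref{eq:pyth} and~\eqref{eq:sum1} show
\begin{equation}\label{eq:sum2}
 \sum_k\|g_{k+1}-g_k\|^2\lesssim N^{1/2}\mu_\ell^2 .
\end{equation}

\step3 Since $D_k\in X_k\subseteq X_{k+1}$, we have $a(D_{k+1}-D_k,D_k)=(g_{k+1}-g_k,\nabla D_k)$. Hence
\[
 \enorm{D_{k+1}-D_k}^2=\enorm{D_{k+1}}^2-\enorm{D_k}^2-2(g_{k+1}-g_k,\nabla D_k).
\]
Summation and~\eqref{eq:sum2} give $\sum_k\enorm{D_{k+1}-D_k}^2\lesssim N^{3/4}\mu_\ell^2$. As in~\eqref{eq:telescope},
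\[
 \kappa\,\nu_k(\RR_k,D_k)^2\le\nu_k(D_k)^2-\nu_{k+1}(D_{k+1})^2+C\mu_\ell\,\enorm{D_{k+1}-D_k}.
\]
Summing once more yields $\sum_k\nu_k(\RR_k,D_k)^2\lesssim N^{7/8}\mu_\ell^2$. Together with~\eqref{eq:sum1}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(i)--(ii)}]
In this proof, constants may depend on $\theta$.

\step1 Let $H:=\min\{H_0,H(\sqrt\theta/2)\}$. Let $\EE$ be the set of all $\ell$ for which $\MM_\ell$ contains an element with $h_T\ge H$. The whole forest contains at most $N_{\rm exc}:=2|\Omega|H^{-d}$ such simplices, and each is marked at most once. Hence $\#\EE\le N_{\rm exc}$. By Proposition~\ref{prop:basic}(ii) and step~(i) of the algorithm, every step with a singular system belongs to $\EE$.

For $\ell\notin\EE$, the criterion~\eqref{eq:doerfler} and Proposition~\ref{prop:compare} give
\[
 \sqrt\theta\,\eta_\ell\le\eta_\ell(\MM_\ell)\le\zeta_\ell(\MM_\ell)+\tfrac12\sqrt\theta\,\eta_\ell .
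\]
With Proposition~\ref{prop:basic}(i), Lemma~\ref{lem:mu}(i), and~\eqref{eq:Dbound}, we conclude that
\begin{equation}\label{eq:regular}
 \mu_\ell\lesssim\eta_\ell\lesssim\zeta_\ell(\MM_\ell)\lesssim\mu_\ell\simeq E_\ell\qquad\text{for all }\ell\notin\EE .
\end{equation}
This proves the estimate in~(i). If $\|h_0\|_{L^\infty(\Omega)}<H_0$, that estimate holds for all $\ell$ by Proposition~\ref{prop:basic}.

\step2 Let $N>2N_{\rm exc}$ and $\ell\in\N_0$. At least $N/2$ of the indices $k=\ell,\dots,\ell+N-1$ lie outside the set $\EE$ of Step~1. For these, Lemma~\ref{lem:mu}(ii) and~\eqref{eq:regular} give
\[
 \mu_{\ell+N}\lesssim\mu_k\lesssim\zeta_k(\TT_k\setminus\TT_{k+1}).
\]
Lemma~\ref{lem:window} then shows $\mu_{\ell+N}^2\lesssim N^{-1/8}\mu_\ell^2$. Fix $N$ so large that $\mu_{\ell+N}\le\mu_\ell/2$ for all $\ell$. Iteration and Lemma~\ref{lem:mu}(ii) give $\mu_{\ell+n}\lesssim2^{-n/N}\mu_\ell$. Since $\mu_\ell\simeq E_\ell$, this is~(ii).
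\end{proof}

\subsection{Estimator concentration \& number of marked elements}
In the next two results, it is essential that the bounds involve only the number of refined elements, regardless of how often these are bisected.

\begin{proposition}\label{prop:conc}
For every $\eps>0$, there is $C''_\eps>0$ such that, for all $\TT_\diamond\le\TT_\star$ in $\T$, there is $\RR\subseteq\TT_\diamond$ with
\[
 \#\RR\le C''_\eps\,\#(\TT_\diamond\setminus\TT_\star)\qquad\text{and}\qquad
 \zeta_\diamond(\TT_\diamond\setminus\RR)\lesssim\eps\mu_\diamond+\mu_\star .
\]
The hidden constant does not depend on $\eps$.
\end{proposition}

\begin{proof}
Let $m:=\#(\TT_\diamond\setminus\TT_\star)$. Let $\UU_1$ consist of the elements of $\TT_\diamond$ that touch a refined element, and $\UU_2$ of those that touch an element of $\UU_1$. Then $\#\UU_2\lesssim m$.

\step1 Put $v:=I_\diamond U_\star$ and $w:=U_\star-v$. For $K\in\TT_\diamond$, we have $e_K(U_\star)\le\|\nabla(U_\star-U_\diamond)\|_K$, and $e_K(U_\star)=0$ if $K\in\TT_\star$. By Lemma~\ref{lem:interp}, $w$ vanishes on all elements outside $\UU_1$, and
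\[
 \enorm w\lesssim\enorm{U_\star-U_\diamond}\le\enorm{u-U_\diamond}\lesssim\mu_\diamond .
\]
Since $U_\diamond$ is also the $a$-orthogonal projection of $U_\star$ onto $X_\diamond$, we have $U_\diamond=v+Y_\diamond(\A\nabla w)$. Proposition~\ref{prop:loc}(i) provides a set $\RR_1\supseteq\UU_2$ with $\#\RR_1\lesssim(1+C_\eps)m$ and
\[
 \nu_\diamond(\TT_\diamond\setminus\RR_1,U_\diamond-v)\lesssim\eps\mu_\diamond .
\]
If $T\in\TT_\diamond\setminus\UU_2$, then $T\in\TT_\star$, and $v=U_\star$ on all elements touching $T$. Hence $\mu_\diamond(T,v)=\mu_\star(T)$. By~\eqref{eq:stab},
\begin{equation}\label{eq:conc1}
 \mu_\diamond(\TT_\diamond\setminus\RR_1)\lesssim\eps\mu_\diamond+\mu_\star .
\end{equation}

\step2 Write $g_\diamond=g'+g''$, where $g'$ is the restriction of $g_\diamond$ to the elements of $\RR_1$. By~\eqref{eq:Dbound} and~\eqref{eq:conc1}, $\|g'\|\lesssim\mu_\diamond$ and $\|g''\|\lesssim\eps\mu_\diamond+\mu_\star$. Proposition~\ref{prop:loc}(i), applied to $g'$, gives a set $\RR_2$ with $\#\RR_2\le C_\eps\#\RR_1$ and
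\[
 \nu_\diamond(\TT_\diamond\setminus\RR_2,D_\diamond)\le\eps\|g'\|+\nu_\diamond(Y_\diamond g'')\lesssim\eps\mu_\diamond+\mu_\star .
\]
The set $\RR:=\RR_1\cup\RR_2$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:card}
Let $\theta<1$. There are $0<\delta<1$ and $C_1>0$, depending also on $\theta$ and $\Cmark$, such that for every step $k$ of Algorithm~\ref{alg} and every $\TT_\star\in\T$ with $\TT_k\le\TT_\star$,
\[
 \mu_\star<\delta\mu_k\quad\Longrightarrow\quad\#\MM_k\le C_1\,\#(\TT_k\setminus\TT_\star).
\]
\end{lemma}

\begin{proof}
The hypothesis forces $\TT_\star\ne\TT_k$, so $m:=\#(\TT_k\setminus\TT_\star)\ge1$. If the system on $\TT_k$ is singular, then $\#\MM_k=1\le m$.

Otherwise, take the set $\RR$ of Proposition~\ref{prop:conc} with $\eps=\delta$. Add to it all $T\in\TT_k$ with $h_T\ge H(\delta)$, of which there are at most $|\Omega|H(\delta)^{-d}$. Since $m\ge1$, the resulting set $\RR'$ satisfies
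\[
 \#\RR'\le\big(C''_\delta+|\Omega|H(\delta)^{-d}\big)\,m .
\]
Propositions~\ref{prop:compare} and~\ref{prop:conc} and $\mu_k\lesssim\eta_k$ give
\[
 \eta_k(\TT_k\setminus\RR')\le\zeta_k(\TT_k\setminus\RR')+\delta\eta_k\le C\delta\,\eta_k,
\]
where $C$ does not depend on $\delta$. Fix $\delta<1$ with $C\delta\le\sqrt{1-\theta}$. Then $\RR'$ satisfies~\eqref{eq:doerfler}, and hence $\#\MM_k\le\Cmark\#\RR'$.
\end{proof}

\subsection{Instance optimality}
From now on, $\theta<1$, and constants may depend on $\theta$ and $\Cmark$.

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(iii)}]
Fix $\ell\in\N_0$ and a competitor $\TT_\star\in\T$.

\step1 For $k\in\N_0$ and $L\in\N$, consider the mesh
\[
 \TT_\diamond:=\TT_k\vee(\TT_{k+L}\wedge\TT_\star).
\]
By Lemma~\ref{lem:mu}(ii)--(iii), $\mu_\diamond\le C_2(\mu_{k+L}+\mu_\star)$, where $C_2$ does not depend on $k$ or $L$. By~(R3), an element of $\TT_k$ is bisected in $\TT_\diamond$ if and only if it is bisected in both $\TT_{k+L}$ and $\TT_\star$. That is,
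\[
 \TT_k\setminus\TT_\diamond=(\TT_k\setminus\TT_{k+L})\cap\BB(\TT_\star).
\]
Put $\delta':=\delta/(2C_2)$, with $\delta$ from Lemma~\ref{lem:card}. By linear convergence, we can fix $L$ such that $\mu_{k+L}\le\delta'\mu_k$ for all $k$. Lemma~\ref{lem:card} then shows
\begin{equation}\label{eq:charge}
 \mu_\star<\delta'\mu_k\quad\Longrightarrow\quad
 \#\MM_k\le C_1\,\#\big((\TT_k\setminus\TT_{k+L})\cap\BB(\TT_\star)\big).
\end{equation}

\step2 Suppose that $\mu_\star<\delta'\mu_k$ for all $k<\ell$. A simplex $T$ belongs to $\TT_k\setminus\TT_{k+L}$ for at most $L$ values of $k$. Indeed, if $k_T$ is the first index with $T\in\BB(\TT_{k_T})$, then every such $k$ satisfies $k_T-L\le k<k_T$. Summing~\eqref{eq:charge} therefore gives
\[
 \sum_{k<\ell}\#\MM_k\le C_1L\,\#\BB(\TT_\star)=C_1L\,(\#\TT_\star-\#\TT_0).
\]
By~(R4), there is a constant $C_3$ such that
\begin{equation}\label{eq:count}
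 \#\TT_\ell-\#\TT_0\le C_3\,(\#\TT_\star-\#\TT_0).
\end{equation}

\step3 Now let $(C_3+1)(\#\TT_\star-\#\TT_0)\le\#\TT_\ell-\#\TT_0$. If $\TT_\star=\TT_0$, then $\mu_\ell\lesssim\mu_\star$ by Lemma~\ref{lem:mu}(ii). Otherwise,~\eqref{eq:count} fails. By Step~2, there is then some $k<\ell$ with $\delta'\mu_k\le\mu_\star$, and Lemma~\ref{lem:mu}(ii) gives $\mu_\ell\lesssim\mu_k\lesssim\mu_\star$. In both cases, $E_\ell\lesssim E_\star$ by Lemma~\ref{lem:mu}(i). This is~\eqref{eq:instance} for a sufficiently large $\Copt\ge C_3+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rates}]
Put $n_\ell:=\#\TT_\ell-\#\TT_0$. For $N:=\lfloor n_\ell/\Copt\rfloor$, instance optimality gives
\[
 E_\ell\le\Copt\min_{\TT_\star\in\T_N}E_\star\le\Copt(N+1)^{-s}\|u\|_{\mathbb A_s}.
\]
Since $n_\ell+1\le2\Copt(N+1)$, the upper bound follows.

For the lower bound, note that $\MM_0,\dots,\MM_\ell$ are disjoint subsets of $\BB(\TT_\ell)\cup\TT_\ell$. By~(R4), $n_{\ell+1}\le C(n_\ell+1)$. Let $N\in\N_0$. If $n_\ell\le N$ for all $\ell$, then $\min_{\T_N}E_\star=0$ by linear convergence. Otherwise, choose $\ell$ with $n_\ell\le N<n_{\ell+1}$. Then
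\[
 (N+1)^s\min_{\TT_\star\in\T_N}E_\star\le C^s(n_\ell+1)^sE_\ell .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fem}]
The scheme~\eqref{eq:fvm} enters the proofs only as a square linear system whose solutions satisfy Lemma~\ref{lem:flux}. Of $G_\star$, we used only its linearity, its elementwise definition, and~\eqref{eq:G}. The Galerkin method satisfies all of this with $G_\star:=0$.
\end{proof}

\section{Examples}\label{sec:examples}
Two examples show that the remaining qualifications in Theorem~\ref{thm:main} are necessary.

\subsection{Example with singular system}\label{sec:singular}
Let $\Omega=(-1,1)^2$, $\bb=0$, $c=0$, and $f=1$. Let $\TT_0$ consist of the four triangles formed by the diagonals. For $t\in\R$, put
\[
 \A(x)=\begin{pmatrix}1+t^2x_1^2&-tx_1\\-tx_1&1\end{pmatrix}\qquad\text{on the upper triangle},
\]
and extend it by $\A(Qx)=Q\A(x)Q^T$, where $Q$ is the rotation by $\pi/2$. This matrix is symmetric, uniformly positive definite, and piecewise Lipschitz.

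The only interior node is the origin. On the upper triangle, its hat function is $\varphi=1-x_2$, so $-\A\nabla\varphi=(-tx_1,1)^T$. The boundary of its box there consists of the two segments from $(0,2/3)$ to $(\pm1/2,1/2)$. Their outer normals, multiplied by their lengths, are $(\pm1/6,1/2)^T$, and the mean of $x_1$ on them is $\pm1/4$. Each segment thus carries the flux $1/2-t/24$. The box has area $4/3$, so~\eqref{eq:fvm} reads
\[
 (4-t/3)\,u_0(0)=4/3 .
\]
For $t=12$, there is no solution. As $t\to12$, the error $\enorm{u-u_0}$ tends to infinity, whereas $E_0\le\enorm u$ stays bounded. Hence the set $\EE$ in Theorem~\ref{thm:main}(i) cannot be omitted on coarse initial meshes, even for pure diffusion.

\subsection{Example with full marking}
Let $\A$ be the identity, $\bb=0$, $c=0$, and $f=1$ on an L-shaped domain. All indicators are positive, so $\theta=1$ leads to uniform refinement. It is classical that uniform meshes with $N$ elements then yield only the rate $N^{-1/3}$, while suitably graded bisection meshes yield $N^{-1/2}$. Thus Theorem~\ref{thm:main}(iii) fails for $\theta=1$, and the range $0<\theta<1$ is sharp.

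\begin{thebibliography}{CKNS08}

\bibitem[BDD04]{BDD04} P.~Binev, W.~Dahmen, R.~DeVore. Adaptive finite element methods with convergence rates. \emph{Numer. Math.} 97 (2004), 219--268.

\bibitem[BHP17]{BHP17} A.~Bespalov, A.~Haberl, D.~Praetorius. Adaptive FEM with coarse initial mesh guarantees optimal convergence rates for compactly perturbed elliptic problems. \emph{Comput. Methods Appl. Mech. Engrg.} 317 (2017), 318--340.

\bibitem[BPX90]{BPX90} J.~H.~Bramble, J.~E.~Pasciak, J.~Xu. Parallel multilevel preconditioners. \emph{Math. Comp.} 55 (1990), 1--22.

\bibitem[BR87]{BR87} R.~E.~Bank, D.~J.~Rose. Some error estimates for the box method. \emph{SIAM J. Numer. Anal.} 24 (1987), 777--787.

\bibitem[CDD02]{CDD02} A.~Cohen, W.~Dahmen, R.~DeVore. Adaptive wavelet methods II: Beyond the elliptic case. \emph{Found. Comput. Math.} 2 (2002), 203--245.

\bibitem[CFPP14]{CFPP14} C.~Carstensen, M.~Feischl, M.~Page, D.~Praetorius. Axioms of adaptivity. \emph{Comput. Math. Appl.} 67 (2014), 1195--1253.

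\bibitem[CKNS08]{CKNS08} J.~M.~Casc\'on, C.~Kreuzer, R.~H.~Nochetto, K.~G.~Siebert. Quasi-optimal convergence rate for an adaptive finite element method. \emph{SIAM J. Numer. Anal.} 46 (2008), 2524--2550.

\bibitem[CLT05]{CLT05} C.~Carstensen, R.~Lazarov, S.~Tomov. Explicit and averaging a posteriori error estimates for adaptive finite volume methods. \emph{SIAM J. Numer. Anal.} 42 (2005), 2496--2521.

\bibitem[CNX12]{CNX12} L.~Chen, R.~H.~Nochetto, J.~Xu. Optimal multilevel methods for graded bisection grids. \emph{Numer. Math.} 120 (2012), 1--34.

\bibitem[DK21]{DK21} L.~Diening, C.~Kreuzer. On the threshold condition for D\"orfler marking. \emph{Comput. Methods Appl. Math.} 21 (2021); arXiv:2003.10940.

\bibitem[DKS16]{DKS16} L.~Diening, C.~Kreuzer, R.~Stevenson. Instance optimality of the adaptive maximum strategy. \emph{Found. Comput. Math.} 16 (2016), 33--68.

\bibitem[D\"or96]{Dor96} W.~D\"orfler. A convergent adaptive algorithm for Poisson's equation. \emph{SIAM J. Numer. Anal.} 33 (1996), 1106--1124.

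\bibitem[DS26]{DS26} L.~Diening, J.~Storn. Optimal AFEM convergence for any bulk parameter smaller than one. arXiv:2610.39719, 2026.

\bibitem[EP16]{EP16} C.~Erath, D.~Praetorius. Adaptive vertex-centered finite volume methods with convergence rates. \emph{SIAM J. Numer. Anal.} 54 (2016), 2228--2255; arXiv:1508.06155.

\bibitem[EP19]{EP19} C.~Erath, D.~Praetorius. Adaptive vertex-centered finite volume methods for general second-order linear elliptic PDEs. \emph{IMA J. Numer. Anal.} 39 (2019); arXiv:1709.07181.

\bibitem[Fei22]{Fei22} M.~Feischl. Inf-sup stability implies quasi-orthogonality. \emph{Math. Comp.} 91 (2022), 2059--2094.

\bibitem[Hac89]{Hac89} W.~Hackbusch. On first and second order box schemes. \emph{Computing} 41 (1989), 277--296.

\bibitem[IP21]{IP21} M.~Innerberger, D.~Praetorius. Instance-optimal goal-oriented adaptivity. \emph{Comput. Methods Appl. Math.} 21 (2021), 109--126.

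\bibitem[KPP13]{KPP13} M.~Karkulik, D.~Pavlicek, D.~Praetorius. On 2D newest vertex bisection: Optimality of mesh-closure and $H^1$-stability of $L_2$-projection. \emph{Constr. Approx.} 38 (2013), 213--234; erratum ibid. 42 (2015).

\bibitem[KS16]{KS16} C.~Kreuzer, M.~Schedensack. Instance optimal Crouzeix--Raviart adaptive finite element methods for the Poisson and Stokes problems. \emph{IMA J. Numer. Anal.} 36 (2016); arXiv:1404.3065.

\bibitem[Li26]{Li26} Y.~Li. Rate optimality of AFEM with maximum marking. arXiv:2611.03387, 2026.

\bibitem[Ste03]{Ste03} R.~Stevenson. Adaptive solution of operator equations using wavelet frames. \emph{SIAM J. Numer. Anal.} 41 (2003), 1074--1100.

\bibitem[Ste07]{Ste07} R.~Stevenson. Optimality of a standard adaptive finite element method. \emph{Found. Comput. Math.} 7 (2007), 245--269.

\bibitem[Ste08]{Ste08} R.~Stevenson. The completion of locally refined simplicial partitions created by bisection. \emph{Math. Comp.} 77 (2008), 227--241.

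\bibitem[Vee16]{Vee16} A.~Veeser. Approximating gradients with continuous piecewise polynomial functions. \emph{Found. Comput. Math.} 16 (2016), 723--750.

\bibitem[Ver13]{Ver13} R.~Verf\"urth. \emph{A posteriori error estimation techniques for finite element methods}. Oxford University Press, 2013.

\bibitem[XZZ06]{XZZ06} J.~Xu, Y.~Zhu, Q.~Zou. New adaptive finite volume methods and convergence analysis. Preprint, 2006.

\end{thebibliography}

\end{document}
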